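\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb{R}}

\title[3-Manifolds with spectrally nonnegative Ricci curvature]{3-Manifolds with spectrally nonnegative Ricci curvature: the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\rho$ be the least eigenvalue of the Ricci tensor of a complete noncompact 3-manifold $M$. We show that if $-\gamma\Delta+\rho\geq 0$ for some $\gamma<2$, then $M$ is diffeomorphic to $\R^3$ unless its universal cover is the product of a line and a nonnegatively curved surface. In particular $\pi_1(M)$ is finitely generated. Both statements fail for $\gamma=2$.
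\end{abstract}
\maketitle

\section{\bf Introduction}

A pointwise lower bound for the Ricci curvature can be weakened to the positivity of a Schr\"odinger operator, and one would like to know how much of the topology is still determined. Let $(M,g)$ be a connected Riemannian manifold without boundary. We denote by $\rho(x)$ the least eigenvalue of the Ricci tensor at $x$, and by $S$ the scalar curvature. For a constant $\gamma\geq0$ and a continuous function $V$, we write $-\gamma\Delta+V\geq0$ if
$$\int_M\gamma|\nabla\varphi|^2+V\varphi^2\geq0\qquad\text{for all }\varphi\in C_c^\infty(M).$$
The condition $-\gamma\Delta+\rho\geq0$ means $\Ric\geq0$ when $\gamma=0$, and it gets weaker as $\gamma$ grows. In dimension 2, Castillon \cite{Cas} showed that a complete noncompact oriented surface satisfying it with $\gamma<4$ is conformal to $\mathbb C$ or $\mathbb C^*$.

In dimension 3, the closed case was treated by Bour and Carron \cite{BC}. The noncompact theory begins with Schoen and Yau \cite{SY}, who used stable minimal surfaces to show that $\Ric>0$ forces $M$ to be $\R^3$. Liu completed the classification under the pointwise condition; see \cite{CMS} for another proof.

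\begin{theorem}[Liu \cite{L}]\label{liu}
A complete noncompact 3-manifold with $\Ric\geq0$ which is not diffeomorphic to $\R^3$ has universal cover isometric to $N^2\times\R$, with $N^2$ a complete surface of nonnegative curvature.
\end{theorem}

Under the spectral condition, manifolds with several ends are understood by the work of Antonelli, Pozzetta and Xu and of Catino, Mari, Mastrolia and Roncoroni. We shall need the 3-dimensional case of their theorem.

\begin{theorem}[\cite{APX}, \cite{CMMR}]\label{split}
A complete 3-manifold with at least two ends and with $-\gamma\Delta+\rho\geq0$ for some $0\leq\gamma<2$ is isometric to $N^2\times\R$, with $N^2$ a closed surface of nonnegative curvature.
\end{theorem}

For manifolds with one end there are two partial results. Carron \cite{Car} proved that $M$ is diffeomorphic to $\R^3$ if it satisfies a Euclidean Sobolev inequality, $\rho_-\in L^{3/2}$, and $-\gamma\Delta-\rho_-\geq0$ for some $\gamma<\frac12$. He allows $\gamma<1$ if the whole Ricci tensor is in $L^{3/2}$. Closest to the present paper is the work of Chai and Sun \cite{CS}. They obtained the conclusion of Theorem \ref{liu} for oriented $M$ when, for some $\gamma<2$, one positive function $u$ satisfies the two inequalities
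\begin{equation}\label{cs}
-\gamma\Delta u+\rho u\geq0,\qquad -\gamma\Delta u+2\rho u\geq0,
\end{equation}
and they remark that $2\rho$ may be replaced by $\frac12S$. The first inequality amounts to $-\gamma\Delta+\rho\geq0$. The second, in the form displayed, already implies the same condition with the constant $\gamma/2<1$.

We show that none of the additional assumptions is needed.

\begin{theorem}\label{main}
Let $M^3$ be complete and noncompact, and suppose that $-\gamma\Delta+\rho\geq0$ for some $0\leq\gamma<2$. If $M$ is not diffeomorphic to $\R^3$, then its universal cover is isometric to $N^2\times\R$, with $N^2$ a complete surface of nonnegative curvature.
\end{theorem}

The range of $\gamma$ is optimal. Let $F$ be any complete hyperbolic surface, and give $F\times\R$ the hyperbolic metric $dt^2+\cosh^2t\,g_F$. Then $\rho=-2$, and the positive function $u=1/\cosh t$ satisfies $\Delta u=-u$. Hence $-2\Delta+\rho\geq0$. The universal cover $\mathbb H^3$ does not split, and the fundamental group is $\pi_1(F)$. The remark at the end of the paper shows that the hypothesis of Theorem \ref{main} is strictly weaker than either version of \eqref{cs}.

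Milnor \cite{M} conjectured that complete manifolds with $\Ric\geq0$ have finitely generated fundamental group. Theorem \ref{liu} confirms this in dimension 3, while there are counterexamples in higher dimensions \cite{BNS}, \cite{WY}. We can now say exactly how far the 3-dimensional statement extends.

\begin{cor}
Let $\gamma\geq0$. Every complete 3-manifold with $-\gamma\Delta+\rho\geq0$ has finitely generated fundamental group if and only if $\gamma<2$.
\end{cor}

\begin{proof}[Proof of the corollary]
If $\gamma<2$, such a manifold is compact, or is $\R^3$, or has nonnegative sectional curvature. In the last case the soul theorem \cite{CG} applies. If $\gamma\geq2$, take $F$ of infinite genus in the example above.
\end{proof}

Part of our argument uses only the scalar curvature, and it gives a second result. The case $a=0$ is a recent theorem of You and Zhang \cite{YZ}, which followed work of Wang \cite{W}, Chodosh, Lai and Xu \cite{CLX}, and Yan and Zhu \cite{YZhu}.

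\begin{theorem}\label{scal}
A complete contractible 3-manifold with $-a\Delta+S\geq0$ for some $0\leq a<6$ is diffeomorphic to $\R^3$.
\end{theorem}

Let us explain the difficulty in Theorem \ref{main}. The spectral condition provides a weight $e^w$ for the area functional, and the method of Schoen and Yau works provided that the resulting stable surfaces are parabolic. The usual proof of parabolicity goes through the Gauss equation and the scalar curvature, but the weight adapted to the scalar curvature is $e^{3w/2}$. The second inequality in \eqref{cs} allows one weight to serve both purposes. We prove parabolicity from outside the surface instead. The scalar curvature gives cutoff functions on the universal cover with small second derivatives in an integral sense. A comparison of areas then shows that they have small Dirichlet energy on any weighted area-minimizing boundary.

To construct these functions we use Stern's level set formula \cite{St}, applied to a logarithm in the spirit of Munteanu and Wang \cite{MW}. Completeness enters through an equation of the type $\Delta G=f|\nabla G|$, a device of Hirsch, Kazaras, Khuri and Zhang \cite{HKKZ}. In the contractible case, the plan of first finding an exhaustion by spheres or tori comes from \cite{CLX}, \cite{YZhu}, \cite{YZ}, and the idea of excluding tori by counting the sheets of minimal meridian disks is Wang's \cite{W}.

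\section{\bf Proof of the theorems}

We begin by making the spectral inequality strict.

\begin{lemma}\label{strict}
Let $M$ be complete and noncompact, let $V\not\equiv0$ be continuous, and suppose that $-\gamma_0\Delta+V\geq0$. For every $\gamma>\gamma_0$ there is a smooth function $w$ with $\Delta w+\gamma^{-1}|\nabla w|^2<V$ everywhere.
\end{lemma}

\begin{proof}
Let $\mathcal Q_0$ and $\mathcal Q$ be the quadratic forms of $-\gamma_0\Delta+V$ and $-\gamma\Delta+V$ on $C_c^\infty(M)$. We claim that for each compact domain $\Omega$ there is $c>0$ with $\mathcal Q(\varphi)\geq c\int_\Omega\varphi^2$. Otherwise there are $\varphi_i$ with $\int_\Omega\varphi_i^2=1$, $\mathcal Q_0(\varphi_i)\to0$ and $\int_M|\nabla\varphi_i|^2\to0$. By the Poincar\'e inequality, a subsequence converges in $H^1_{loc}$ to a nonzero constant. The Cauchy--Schwarz inequality for $\mathcal Q_0$ gives $\mathcal Q_0(\varphi_i,\psi)\to0$ for every $\psi\in C_c^\infty(M)$. Thus $\int V\psi=0$ for every $\psi$, which is impossible.

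Summing these inequalities over an exhaustion, with weights $2^{-j}$, we find a continuous function $p>0$ such that $\mathcal Q(\varphi)\geq\int p\varphi^2$. Choose a smooth $V'$ with $V-p<V'<V$. Then $-\gamma\Delta+V'\geq0$, so by \cite[Theorem 1]{FS} the equation $\gamma\Delta u=V'u$ has a smooth positive solution. Take $w=\gamma\log u$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.}
If $\rho\equiv0$, Theorem \ref{liu} applies. Otherwise we increase $\gamma$ slightly, keeping $\gamma<2$, and Lemma \ref{strict} gives a smooth $w$ with
\begin{equation}\label{ric}
\rho>\Delta w+\gamma^{-1}|\nabla w|^2.
\end{equation}
Since $S\geq3\rho$, the function $v=\frac32w$ and the constant $b=\frac4{3\gamma}$ satisfy
\begin{equation}\label{sc}
S>2\Delta v+b|\nabla v|^2,\qquad b>\tfrac23.
\end{equation}

Lift $g$ and $w$ to the universal cover $\tilde M$. Multiplying \eqref{ric} by $\varphi^2$ and integrating by parts, we see that $-\gamma\Delta+\rho\geq0$ on $\tilde M$. By Theorem \ref{split} we may assume that $\tilde M$ has one end. For a simply connected noncompact 3-manifold this is equivalent to the vanishing of $H^1_c\cong H_2$. Hence $\tilde M$ is contractible, and consequently $\pi_1(M)$ is torsion free. We will show first that $\pi_1(M)$ is trivial, and then that $M$ is $\R^3$. Both steps rest on the following lemma.

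\begin{lemma}\label{key}
Let $X^3$ be complete and contractible, and suppose that \eqref{sc} holds on $X$ for some smooth $v$ and some constant $b$. Let $Q\subset X$ be compact.
\begin{enumerate}
\item[(a)] $Q$ lies in the interior of a compact domain whose boundary is a sphere or a torus.
\item[(b)] There are $\eta_j\in C_c^\infty(X)$, equal to $1$ on $Q$, such that
$$\int_X\big|\nabla|\nabla\eta_j|^2\big|+|\nabla\eta_j|^2|\nabla v|\to0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Call a smooth compact connected domain \emph{filled} if its complement is connected. Since $X$ is simply connected with one end, every compact set lies in a filled domain, filled domains have connected boundary, and every closed connected embedded surface bounds exactly one compact domain. We may assume that $Q$ is filled. Fix a compact neighborhood $Q'$ of $Q$. Let $L\geq1$, and put $\kappa=(e^L-1)^{-1}<1$. The positive constants $c$ and $C$ below do not depend on $L$.

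\smallskip
\emph{Step 1. A boundary value problem.}
By completeness there is a filled domain $\Omega\supset Q'$ with $\dist(Q',\partial\Omega)>4\kappa^{-2}$. The region $W=\Omega\setminus\Int Q$ is connected. Let $G_0$ be the harmonic function on $W$ equal to $1$ on $\partial Q$ and to $0$ on $\partial\Omega$, and set
$$m=1+\max_{\partial\Omega}\big(|\nabla G_0|+2|H_{\partial\Omega}|+2|\nabla v|\big),$$
where $H_{\partial\Omega}$ is the mean curvature. There is a smooth positive function on $\Omega$, with gradient at most $\frac12$, which equals $\kappa^{-2}$ on $Q'$ and $1/m$ on $\partial\Omega$. Its reciprocal $f$ satisfies
$$f=\kappa^2\ \text{ on }Q',\qquad f=m\ \text{ on }\partial\Omega,\qquad|\nabla f|\leq\tfrac12f^2.$$
Choose $s>0$ with $s\int_Wf^2\leq\kappa^2$, and consider the problem
\begin{equation}\label{pde}
\Delta G=f\big(\sqrt{|\nabla G|^2+s^2}-s\big)\ \text{ in }W,\qquad G|_{\partial Q}=1,\qquad G|_{\partial\Omega}=0.
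\end{equation}
The equation reads $\Delta G=\langle B,\nabla G\rangle$, where $B=f\nabla G/(\sqrt{|\nabla G|^2+s^2}+s)$ has length at most $f$. The solutions of all the linear problems with $|B|\leq f$ lie between $0$ and $1$, and they are uniformly bounded in $W^{2,p}$ for each $p<\infty$. So Schauder's fixed point theorem in $C^1(W)$ gives a solution $G$ of \eqref{pde}, which is smooth up to the boundary by elliptic regularity.

Put $h=|\nabla G|$. By the strong maximum principle and the Hopf lemma, $0<G<1$ in $\Int W$ and $h>0$ on $\partial W$. Since $G$ is subharmonic, $G\leq G_0$, and so $h\leq|\nabla G_0|$ on $\partial\Omega$. Thus
\begin{equation}\label{outer}
h+2|H_{\partial\Omega}|+2|\nabla v|\leq f\quad\text{on }\partial\Omega.
\end{equation}
On $Q'\cap W$ we have $|B|\leq1$, and the right side of \eqref{pde} is a $1$-Lipschitz function of $h$. Local $W^{2,p}$ estimates followed by Schauder estimates give
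\begin{equation}\label{inner}
|\nabla G|+|\nabla^2G|\leq C\quad\text{on }\partial Q.
\end{equation}
Finally, $\dv(f\nabla G)\geq f^2(h-s)-\frac12f^2h$. Integrating over $W$, we obtain
\begin{equation}\label{flux}
\frac12\int_Wf^2h+\int_{\partial\Omega}fh\leq\int_{\partial Q}fh+s\int_Wf^2\leq C\kappa^2.
\end{equation}

Define $T=\log(1+G/\kappa)$, so that $T=0$ on $\partial\Omega$ and $T=L$ on $\partial Q$. Let $t\in(0,L)$ be a regular value and let $\Sigma_t=\{T=t\}$. Each component of $\Sigma_t$ bounds a compact domain in $\Omega$. This domain contains $Q$, for otherwise it would lie in $W$, and $G$ would be constant on it by the maximum principle. Two such domains would be nested, and $G$ would be constant between their boundaries. Therefore $\Sigma_t$ is connected and encloses $Q$. In particular $\chi(\Sigma_t)\leq2$.

\smallskip
\emph{Step 2. A pointwise inequality.}
Let $k=|\nabla T|=h/(G+\kappa)$ and $\mu=fh/(\sqrt{h^2+s^2}+s)$. The function $\mu$ is Lipschitz, $0\leq\mu\leq f$, and
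$$\Delta T=zk,\qquad\text{where }z=\mu-k.$$
On the set $\{k>0\}$ put $\nu=\nabla T/k$, $\ell=\log k$ and $y=\partial_\nu\ell$. Let $A$, $H=\dv\nu$, $K$ and $\nabla^\top$ be the second fundamental form, mean curvature, Gaussian curvature and gradient of the level surfaces. Then $H=z-y$ and
$$P:=k^{-1}\big(|\nabla^2T|^2-|\nabla k|^2\big)=k\big(|A|^2+|\nabla^\top\ell|^2\big).$$
The Bochner formula says that
\begin{equation}\label{boch}
\Delta k=P+k\Ric(\nu,\nu)+\partial_\nu\Delta T.
\end{equation}
Also $\dv(z\nabla T)=\dv((\Delta T)\nu)=\partial_\nu\Delta T+kzH$. Using the Gauss equation $2\Ric(\nu,\nu)=S-2K+H^2-|A|^2$ and then $|A|^2\geq\frac12H^2$, we find
\begin{align*}
2\dv(\nabla k-z\nabla T)&=k\big(S-2K+H^2+|A|^2+2|\nabla^\top\ell|^2-2zH\big)\\
&\geq k\big(S-2K+\tfrac32|\nabla\ell|^2-zy-\tfrac12z^2\big).
\end{align*}
Consider the vector field
$$Z=2(\nabla k-z\nabla T)-k\nabla T-2k\nabla v.$$
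We have $\dv(k\nabla T)=k^2(y+z)$ and $\dv(k\nabla v)=k(\Delta v+\langle\nabla\ell,\nabla v\rangle)$. Moreover
$$-zy-\tfrac12z^2-k(y+z)=\tfrac12k^2-\mu y-\tfrac12\mu^2.$$
Together with \eqref{sc}, this gives
$$\dv Z\geq k\Big(\tfrac12k^2+\tfrac32|\nabla\ell|^2-2\langle\nabla\ell,\nabla v\rangle+b|\nabla v|^2-\mu y-\tfrac12\mu^2-2K\Big).$$
The quadratic form in $(\nabla\ell,\nabla v)$ is positive definite, because $b>\frac23$. Absorbing the term $\mu y$, we arrive at
\begin{equation}\label{point}
\dv Z\geq c\big(k^3+k^{-1}|\nabla k|^2+k|\nabla v|^2\big)-Cf^2k-2kK.
\end{equation}

\smallskip
\emph{Step 3. Integration.}
Write $Z=2\nabla k+kY$. The field $Y$ is bounded on $\{k>0\}$, and $kY$ is Lipschitz on $W$. By \eqref{boch}, $\dv Z-2P$ is bounded on $\{k>0\}$. (These bounds may depend on $L$.) Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. If $n$ is the outer normal of $W$ and $\delta>0$ is small, then
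$$\int_W\zeta(k/\delta)\dv Z=\int_{\partial W}\langle Z,n\rangle-\frac1\delta\int_W\zeta'(k/\delta)\langle\nabla k,Z\rangle\leq\int_{\partial W}\langle Z,n\rangle+O(\delta),$$
since $\langle\nabla k,Z\rangle\geq-\frac18k^2|Y|^2$. Let $\delta\to0$. By monotone convergence, $P$ is integrable on $\{k>0\}$ and
$$\int_{\{k>0\}}\dv Z\leq\int_{\partial W}\langle Z,n\rangle.$$
As $k|A|^2\leq P$, the Gauss equation shows that $kK$ is integrable too. The coarea formula, Sard's theorem and the Gauss--Bonnet theorem now give $\int_{\{k>0\}}kK=2\pi\int_0^L\chi(\Sigma_t)\,dt$.

On $\partial Q$ we have $|Z|\leq C$ by \eqref{inner}. On $\partial\Omega$ we have $n=-\nu$ and $k=h/\kappa$, so by \eqref{outer}
$$\langle Z,n\rangle=k^2+2k(H+\partial_\nu v)\leq\kappa^{-2}fh.$$
Hence \eqref{flux} gives $\int_{\partial W}\langle Z,n\rangle\leq C$. It also gives $\int_Wf^2k\leq\kappa^{-1}\int_Wf^2h\leq C$. Integrating \eqref{point}, we conclude that
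\begin{equation}\label{est}
c\int_{\{k>0\}}\big(k^3+k^{-1}|\nabla k|^2+k|\nabla v|^2\big)\leq4\pi\int_0^L\chi(\Sigma_t)\,dt+C\leq8\pi L+C.
\end{equation}

If every regular level had genus at least two, \eqref{est} would give $8\pi L\leq C$. Taking $L$ large proves (a).

For (b), let $\eta=\zeta(3T/L)$ on $W$, extended by $1$ on $Q$ and by $0$ outside $\Omega$. Then $\eta\in C_c^\infty(X)$. The integrand in (b) vanishes outside $\{k>0\}$, and on this set it is at most
$$CL^{-2}\big(k^3+k|\nabla k|+k^2|\nabla v|\big)\leq CL^{-2}\big(k^3+k^{-1}|\nabla k|^2+k|\nabla v|^2\big).$$
By \eqref{est} its integral is at most $C/L$. Letting $L\to\infty$ proves the lemma.
\end{proof}

Next we record the weighted stability inequality. Let $\phi$ be a smooth function on a 3-manifold. The area of a surface in the metric $e^\phi g$ is $\int e^\phi$, where integrals and derivatives refer to $g$. If a two-sided surface $\Sigma$ is minimal and stable in $e^\phi g$, then $H=-\partial_\nu\phi$ and
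$$\int_\Sigma e^\phi\big(\Ric(\nu,\nu)+|A|^2-\nabla^2\phi(\nu,\nu)\big)\varphi^2\leq\int_\Sigma e^\phi|\nabla^\top\varphi|^2$$
for compactly supported Lipschitz $\varphi$. Here $\nabla^2\phi(\nu,\nu)=\Delta\phi-\Delta_\Sigma\phi+H^2$. Substituting $\varphi=e^{-\phi/2}\eta$ and integrating the term $\eta^2\Delta_\Sigma\phi$ by parts, we get
\begin{equation}\label{stab}
\int_\Sigma\big(\Ric(\nu,\nu)+|A|^2-H^2-\Delta\phi\big)\eta^2\leq\int_\Sigma\big|\nabla^\top\eta+\tfrac12\eta\nabla^\top\phi\big|^2.
\end{equation}

\medskip
\noindent\emph{The fundamental group is trivial.}
Suppose not. Then $\tilde M$ has a deck transformation $\sigma$ of infinite order, and $\sigma$ preserves $\hat g=e^wg$. We construct a nonempty area-minimizing boundary in $(\tilde M,\hat g)$, by an argument familiar from periodic variational problems (compare \cite{CL}). It does not require $\hat g$ to be complete. In the next two paragraphs, total variation and perimeter refer to $\hat g$.

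Choose a smooth function $\theta_0$ on $\tilde M$ with $\theta_0\circ\sigma=\theta_0+1$. Exhaust $\tilde M/\langle\sigma\rangle$ by smooth connected precompact open sets $U_i$, with preimages $\tilde U_i\subset\tilde M$. Among the functions $\theta=\theta_0+\xi$ on $\tilde U_i$, where $\xi$ is lifted from $BV(U_i)$, minimize the mass of $D\theta$ over $U_i$. After normalizing $\xi$ to have mean zero, the Poincar\'e inequality and compactness in $BV$ give a minimizer $\theta_i$. Let $J_i$ be the minimum. We claim that $\theta_i$ has least gradient in $\tilde U_i$. Suppose that adding a compactly supported $\beta\in BV(\tilde U_i)$ changes the total variation by $e$. Choose $n\geq1$ so that the translates of the support of $\beta$ by the powers of $\sigma^n$ are disjoint, and put
$$\theta'=\theta_i+\sum_{j\in\mathbb Z}\beta\circ\sigma^{nj},\qquad\theta''=\frac1n\sum_{j=0}^{n-1}(\theta'\circ\sigma^j-j).$$
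The mass of $D\theta'$ over $\tilde U_i/\langle\sigma^n\rangle$ is $nJ_i+e$. By convexity, the mass of $D\theta''$ is no larger. But $\theta''\circ\sigma=\theta''+1$, so the latter mass is at least $nJ_i$. Thus $e\geq0$, as claimed.

The superlevel sets of a function of least gradient minimize perimeter under compactly supported changes \cite{BDG}. Fix a connected precompact open set $O\subset\tilde M$ which contains a small ball and its image under $\sigma$. For large $i$ we have $O\subset\tilde U_i$, and $\theta_i$ is not almost everywhere constant on $O$. Hence some superlevel set of $\theta_i$ has positive perimeter in $O$. By the compactness theorem and the lower density bound for minimizing boundaries, a subsequence of these sets converges to a set $F$ which minimizes perimeter in $\tilde M$ and whose boundary $\Sigma$ meets $\overline O$. In dimension 3 such a boundary is a smooth properly embedded surface; see \cite[\S37]{Si} for these facts. It is two-sided, and it is stable in $\hat g$.

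We return to the metric $g$. By \eqref{ric}, the function $q=\rho-\Delta w-\frac12|\nabla w|^2$ is positive. Apply \eqref{stab} with $\phi=w$. Since $|\nabla w|^2=|\nabla^\top w|^2+H^2$ and $|A|^2\geq\frac12H^2$, the integrand on the left is at least $(q+\frac12|\nabla^\top w|^2)\eta^2$. The integrand on the right is at most $2|\nabla^\top\eta|^2+\frac12\eta^2|\nabla^\top w|^2$. Therefore
\begin{equation}\label{hardy}
\int_\Sigma q\eta^2\leq2\int_\Sigma|\nabla\eta|^2\qquad\text{for all }\eta\in C_c^\infty(\tilde M).
\end{equation}

If $U\subset\tilde M$ is a smooth precompact open set, comparison of $F$ with $F\cup U$ gives $\int_{\Sigma\cap U}e^w\leq\int_{\partial U}e^w$. Apply this to the sets $\{\psi>t\}$, where $0\leq\psi\in C_c^\infty(\tilde M)$, and integrate over $t>0$. The coarea formula yields
$$\int_\Sigma e^w\psi\leq\int_{\tilde M}e^w|\nabla\psi|.$$
Now use Lemma \ref{key}(b) on $\tilde M$, with $Q$ a closed ball centered on $\Sigma$, and take $\psi=e^{-w}|\nabla\eta_j|^2$. As $w=\frac23v$, we get
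$$\int_\Sigma|\nabla\eta_j|^2\leq\int_{\tilde M}\big|\nabla|\nabla\eta_j|^2\big|+|\nabla\eta_j|^2|\nabla w|\to0.$$
Then \eqref{hardy} gives $\int_{\Sigma\cap Q}q=0$, a contradiction. So $M=\tilde M$ is contractible.

\medskip
\noindent\emph{The contractible case.}
From here on we use only that $M$ is complete, contractible, and satisfies \eqref{sc}. We need a local form of the Cohn-Vossen inequality. Its proof is a variant of the test function argument in \cite{Cas}.

\begin{lemma}\label{disk}
Given $0<\Lambda<4$ and $q_0>0$, there is $R>1$ with the following property. Let $D$ be a compact Riemannian disk, let $E\subset D$ be a smooth closed disk with $\dist(E,\partial D)>R$, and let $r=\dist(\cdot,E)$. Let $q\geq0$ be continuous on $D$, with $q\geq q_0$ on $\{r\leq1\}$. Suppose that
\begin{equation}\label{two}
\int_Dq\eta^2\leq\int_D\Lambda|\nabla\eta|^2+K\eta^2
\end{equation}
for all Lipschitz $\eta$ supported in $\{r\leq R\}$. Then $\int_Eq\leq2\pi$.
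\end{lemma}

\begin{proof}
Choose $\alpha\geq2$ with $(4-\Lambda)\alpha\geq2$, and put $\lambda=1+4\alpha/q_0$ and $R=\lambda+1$. Let $l(t)$ be the length of $\{r=t\}$. The Fiala--Hartman inequality (\cite{Ha}, \cite[Chapter 4]{SST}) states that
$$l'(t)\leq2\pi-\int_{\{r\leq t\}}K$$
in the sense of distributions on $(0,\dist(E,\partial D))$. Let $\xi$ be smooth on $[0,\infty)$, with $\xi=0$ near $0$, $\xi'=1$ on $[1,\infty)$ and $0\leq\xi''\leq2$. Then $t-1\leq\xi(t)\leq t$. The function $\eta(t)=(1-\xi(t)/\lambda)_+^\alpha$ is nonincreasing, equals $1$ near $0$, and vanishes for $t\geq R$. Hence
$$\int_DK\eta(r)^2=-\int_0^R(\eta^2)'\Big(\int_{\{r\leq t\}}K\Big)dt\leq2\pi-\int_0^R(\eta^2)''\,l\,dt.$$
Where $\eta>0$, a computation gives
$$\Lambda\eta'^2-(\eta^2)''=\Big(\frac{\alpha(2-(4-\Lambda)\alpha)\xi'^2}{(\lambda-\xi)^2}+\frac{2\alpha\xi''}{\lambda-\xi}\Big)\eta^2.$$
This is at most $q_0\eta^2$ on $[0,1]$, and it is nonpositive on $[1,\infty)$. So \eqref{two}, applied to $\eta(r)$, gives
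$$\int_Eq+q_0\int_0^1\eta^2l\,dt\leq2\pi+q_0\int_0^1\eta^2l\,dt,$$
which proves the lemma.
\end{proof}

Now let $q=\frac12(S-2\Delta v-b|\nabla v|^2)$, a positive function on $M$. We check that two-sided stable minimal surfaces for the metric $e^vg$ satisfy \eqref{two} in the metric induced by $g$. By the Gauss equation,
\begin{align*}
\Ric(\nu,\nu)+|A|^2-H^2-\Delta v&=q-K+\tfrac b2|\nabla v|^2+\tfrac12|A|^2-\tfrac12H^2\\
&\geq q-K+\tfrac b2|\nabla^\top v|^2,
\end{align*}
where we used $H=-\partial_\nu v$, $|A|^2\geq\frac12H^2$ and $b>\frac12$. On the other hand,
$$\big|\nabla^\top\eta+\tfrac12\eta\nabla^\top v\big|^2\leq\frac{2b}{2b-1}|\nabla^\top\eta|^2+\frac b2\eta^2|\nabla^\top v|^2.$$
Thus \eqref{stab} with $\phi=v$ gives \eqref{two} with $\Lambda=2b/(2b-1)$. Since $b>\frac23$, we have $\Lambda<4$.

Suppose that $M$ is not diffeomorphic to $\R^3$. An increasing union of open 3-balls is $\R^3$ \cite{Br}, and smooth structures on 3-manifolds are unique. So some compact set $Q\subset M$ lies in no embedded closed ball. By van Kampen's theorem and the Poincar\'e conjecture \cite{P}, every embedded sphere in $M$ bounds a ball. Lemma \ref{key}(a) therefore gives an exhaustion by compact domains $N_j$ with torus boundary, where $Q\subset N_0$ and $N_j\subset\Int N_{j+1}$.

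By the loop theorem, $\partial N_j$ has a compressing disk. No compressing disk lies outside $N_j$, since adding a neighborhood of it to $N_j$ would give a ball containing $Q$. So the disk lies inside, cutting along it gives a ball, and $N_j$ is a solid torus. After passing to a subsequence, the core of $N_j$ is null-homotopic in $N_{j+1}$.

For solid tori $N\subset\Int N'$, the geometric index $I(N,N')$ is the least number of points in which a meridian disk of $N'$ meets a core of $N$ transversally. Schubert \cite{Sch} proved that $I(N,N'')=I(N,N')I(N',N'')$ for three nested solid tori. Here $I(N_j,N_{j+1})$ is even, because the algebraic intersection number vanishes. It is not zero, because $N_j$ lies in no ball. Hence
\begin{equation}\label{index}
I(N_0,N_j)\geq2^j.
\end{equation}

Fix $j\geq1$. Let $q_0$ be the minimum of $q$ on the closed $1$-neighborhood of $N_{j+1}$, and let $R$ be given by Lemma \ref{disk}. By completeness there is $i$ such that $\Int N_i$ contains the closed $(R+1)$-neighborhood of $N_{j+1}$. Give $N_i$ a metric which has strictly convex boundary and equals $e^vg$ on this neighborhood. By Meeks and Yau \cite{MY}, a smooth meridian of $\partial N_i$ bounds a properly embedded disk $D\subset N_i$ of least area for this metric. After a small isotopy of $N_j$, which does not affect \eqref{index}, $D$ is transverse to $\partial N_j$.

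Let $\Pi$ be any component of $D\cap N_j$. Lemma \ref{disk} applies to $D$, with the metric induced by $g$, and to every smooth closed disk $E\subset\Pi$. Since $\Pi$ is connected, it contains such disks whose complement in $\Pi$ has arbitrarily small area. Therefore
\begin{equation}\label{upper}
\int_\Pi q\leq2\pi.
\end{equation}

We now find a component for which this integral is large. Cut $D$ into pieces along $D\cap\partial N_j$. The boundary curves of a piece which are inessential on $\partial N_j$ can be capped off, innermost first, by disjoint disks in a thin collar of $\partial N_j$, on the same side as the piece. If all curves of $D\cap\partial N_j$ were inessential, capping off the piece containing $\partial D$ would give a meridian disk of $N_i$ disjoint from $N_j$, and $N_j$ would lie in a ball. So some curve is essential on $\partial N_j$. Among these choose one, $\Gamma$, which is innermost in $D$, and let $\Pi$ be the piece adjacent to $\Gamma$ in the subdisk bounded by $\Gamma$. Capping off its other boundary curves gives a compressing disk for $\partial N_j$. As we have seen, this disk must lie in $N_j$. Thus $\Pi$ is a component of $D\cap N_j$, and inside $N_0$ it coincides with a meridian disk of $N_j$.

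Fix an identification $N_0=B^2\times\mathbb S^1$, independent of $j$. For almost every $x\in B^2$ the core $\{x\}\times\mathbb S^1$ is transverse to $\Pi$, and by \eqref{index} it meets $\Pi$ at least $2^j$ times. The area formula for the projection to $B^2$ shows that $\Pi\cap N_0$ has area at least $c2^j$, with $c>0$ independent of $j$. By \eqref{upper},
$$c\,2^j\min_{N_0}q\leq2\pi.$$
This is false for large $j$. Hence $M$ is diffeomorphic to $\R^3$, and Theorem \ref{main} is proved. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{scal}.}
By the contractible case above, it suffices to find a complete metric satisfying \eqref{sc}. If $S\not\equiv0$, choose $a<a'<6$. Lemma \ref{strict} gives $w$ with $S>\Delta w+|\nabla w|^2/a'$, and we take $v=w/2$ and $b=4/a'$. If $S\equiv0$ and $\Ric\not\equiv0$, Kazdan's deformation theorem \cite{K} gives a complete metric of positive scalar curvature, and we take $v=0$ and $b=1$. In the remaining case $\Ric\equiv0$, the manifold is flat and simply connected, so it is $\R^3$. \qed

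\begin{remark}
There are metrics which satisfy the hypothesis of Theorem \ref{main} but neither version of \eqref{cs}. Put $\rho^*=\min(\rho,\frac12S)$. As $S\geq3\rho$, either version implies $-\gamma\Delta+\rho^*\geq0$ for some $\gamma<2$. Let $g_s$, $s\geq0$, be a smooth family of metrics on $\R^3$ such that $g_0$ is Euclidean, $g_s=g_0$ for $r\geq2$, and $g_s=dr^2+s^{-2}\sinh^2(sr)g_{\mathbb S^2}$ for $r\leq1$. Let $\gamma(s)$ be the supremum of $-\int\rho\varphi^2/\int|\nabla\varphi|^2$ for $g_s$, and define $\gamma^*(s)$ in the same way from $\rho^*$. Both are finite and continuous in $s$, by the Sobolev inequality. For $s>0$ we have $\gamma(s)>0$, and by Rellich's theorem and the maximum principle this supremum is attained by a positive function in $\dot H^1$. Since $\rho^*<\rho$ on the unit ball, $\gamma(s)<\gamma^*(s)$. Moreover $\gamma^*(0)=0$, while the first Dirichlet eigenfunction of the unit ball gives $\gamma^*(s)\geq3s^2/(s^2+\pi^2)$. So there is $s$ with $\gamma(s)<\gamma^*(s)=2$, and $g_s$ is the required metric.
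\end{remark}

\end{document}
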